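\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Torsion-free simple subgroups of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E32; Secondary 20H20, 20E06, 22E15}
\keywords{simple groups, torsion-free groups, linear groups}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
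\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{abstract}
We show that $\SO_3(\R)$, $\SL_2(\R)$ and every other connected Lie group with simple Lie algebra contains a dense torsion-free simple subgroup. This subgroup can be made to contain any given countable torsion-free subgroup that meets the centre trivially. In any characteristic, every torsion-free linear group of degree $n$ embeds in a torsion-free simple linear group of degree $n+1$. Torsion-free simple linear groups were recently found by Nnuga Mongo among the norm one groups of division algebras. Our results show that the least degree of such a group is $2$.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{linear of degree $n$} if it embeds in $\GL_n(K)$ for some field $K$. It is \emph{simple} if it is nontrivial and has no proper nontrivial normal subgroup, closed or otherwise. The familiar simple linear groups have many elements of finite order, and S.~Thomas asked whether there is one that is torsion-free \cite[Problem MA4]{BMS}. A positive answer was given recently by Nnuga Mongo \cite{NM}, using division algebras over $\Q$ of degree $15$ and higher. As noted there, this does not determine the least possible degree. That is the first part of the following question. The other two parts ask how widespread such groups are.

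\begin{question}\label{q:main}
What is the least degree of a torsion-free simple linear group? Which simple Lie groups contain such a group? Which groups can be embedded in one?
\end{question}

Theorems \ref{thm:lie} and \ref{thm:alg} settle all three parts. The least degree is $2$, every connected simple Lie group contains an example, and every torsion-free linear group embeds in one.

An infinite simple linear group is never finitely generated, because finitely generated linear groups are residually finite by Malcev's theorem. The periodic ones are the groups of Lie type over locally finite fields, by work of Belyaev, Borovik, Hartley--Shute and Thomas; see \cite{Th}. The other standard examples also come from rational points of algebraic groups, and so do those of \cite{NM}. There $D$ is a central division algebra over $\Q$ of odd degree, none of whose completions is a division algebra. The first condition makes $\SL_1(D)$ torsion-free. The second makes it simple, by the case of the Margulis--Platonov conjecture completed by Segev and Seitz \cite{Seg,SS}. The second condition cannot be met when the degree is a prime power.

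Simple linear groups without involutions also arise in model theory. Over a field of finite Morley rank and characteristic zero, an infinite simple definable linear group that is not Zariski closed would consist of semisimple elements \cite{Po} and would have no involutions \cite{BB}. We shall see that even $\SO_3(\R)$ has infinite simple subgroups with these two properties. We make no claim about their first order theory.

The groups that we build have no torsion and no commutation beyond what is forced on them. Recall that $L\le H$ is \emph{malnormal} if $L\cap wLw^{-1}=1$ for all $w\in H\smallsetminus L$.

\begin{defi}\label{def:tame}
A group $H$ is a \emph{tame extension} of a subgroup $L$ if $L$ is malnormal in $H$, and every element of $H$ that is not conjugate into $L$ has infinite cyclic centralizer.
\end{defi}

In a tame extension every element of finite order is conjugate into $L$, and so is every noncyclic abelian subgroup.

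\begin{theorem}[Simple subgroups of Lie groups]\label{thm:lie}
Let $S$ be a connected real Lie group with simple Lie algebra, and let $L<S$ be a countable torsion-free subgroup with $L\cap Z(S)=1$. Then $L$ is contained in a countable dense subgroup $H<S$ that is simple and is a tame extension of $L$. In particular $H$ is torsion-free.

If the complexified Lie algebra of $S$ has a simply laced root system, then $L$ may be allowed to have torsion, and all conclusions except the last one still hold.
\end{theorem}

A torsion-free simple subgroup meets the centre trivially. So $H$ is linear through the adjoint representation, and the first paragraph describes exactly which countable subgroups of $S$ lie in a torsion-free simple subgroup. If the field may be enlarged, we need no restriction on cardinality or characteristic, and simplicity becomes uniform.

\begin{theorem}[Embedding in simple linear groups]\label{thm:alg}
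Let $G$ be a connected almost simple algebraic group over an algebraically closed field $K$, and let $L<G(K)$ be torsion-free. Then there are a field $K'\supset K$ and a torsion-free simple group $H<G(K')$ that is a tame extension of $L$. Moreover, for every $1\ne g\in H$, every element of $H$ is a product of $3\dim G$ conjugates of $g$ in $H$.
\end{theorem}

\begin{cor}\label{cor:ex}
\leavevmode
\begin{enumerate}
\item In every characteristic the least degree of a torsion-free simple linear group is $2$. There are examples of degree $2$ all of whose abelian subgroups are cyclic, and such examples exist in $\SL_2(\R)$, $\SU(2)$ and $\SO_3(\R)$.
\item Every torsion-free linear group of degree $n$ embeds in a torsion-free simple linear group of degree $n+1$.
\item Every $S$ as in Theorem \ref{thm:lie} contains $2^{\aleph_0}$ pairwise nonisomorphic countable torsion-free simple groups.
\item For every set $\Sigma$ of primes, $\SO_3(\R)$ has an infinite simple subgroup that contains an element of prime order $p$ exactly when $p\in\Sigma$.
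\item The group $\SL_2(\R)$ contains a torsion-free simple group on which commutator length is unbounded.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) take $L=1$ in the two theorems. Degree $1$ is impossible because abelian simple groups are finite. For (2) embed $\GL_n$ in $\SL_{n+1}$ and apply Theorem \ref{thm:alg}.

For (3), a nontrivial one-parameter subgroup of $S$ contains a copy of $\Q$ that meets the countable group $Z(S)$ trivially. Let $L$ run over its subgroups $\Z[1/p:p\in\Sigma]$ with $\Sigma\neq\emptyset$. These are pairwise nonisomorphic, and up to conjugacy $L$ is the only noncyclic maximal abelian subgroup of $H$. For (4) let $L$ be generated by rotations of the orders $p\in\Sigma$ about one axis.

For (5) let $S$ be the universal cover of $\SL_2(\R)$, and let $L$ be generated by a lift of an irrational rotation. Then $H$ maps injectively to $\SL_2(\R)$. The translation number is a quasimorphism on $S$, so for each $r$ it is bounded on products of $r$ commutators. It is unbounded on $L$.
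\end{proof}

The proofs rest on the idea by which Glasner and Gulko \cite{GG} obtained nonsplit linear sharply $2$-transitive groups. They carry out an infinite sequence of free constructions inside one fixed matrix group. Each step is realized by generic elements, and each unwanted relation is excluded by moving the parameters until they become very proximal.

Their steps are free products and HNN extensions. The classical route to simplicity \cite{HNN} uses HNN extensions to make all elements of infinite order conjugate, which eigenvalues forbid in a linear group. We attach a pair of pants instead. Its boundary curves are glued to three words, two in the normal closure of $g$ and one in a prescribed coset of it. These words are independent generic elements of the ambient group. This lets the groups on both sides of the gluing stay generic at the same time.

Several other ingredients are borrowed. Linearity of free products and amalgams by means of a transcendental parameter goes back to Nisnevi\v{c} and to Shalen \cite{Sh}. Separating a word from the identity by high powers of a twist is Baumslag's method \cite{Ba}. Breuillard, Gelander, Souto and Storm \cite{BGSS} used it to embed surface groups densely in Lie groups. Lemma \ref{lem:visible} is a variant of known facts on identities with constants \cite{To,Go}, and Lemma \ref{lem:products} collects standard facts on products of conjugacy classes. We include proofs of both.

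Unlike the construction of \cite{NM}, ours uses new transcendental parameters at every step, and it does not answer the following question.

\begin{question}
Does $\SL_2(\overline{\Q})$, or even $\SL_2(\Q)$, contain a torsion-free simple subgroup?
\end{question}

\section{Proof}

\subsection{The main induction}\label{sec:ind}
Throughout, $G$ is a connected almost simple algebraic group over an algebraically closed field $K$, and $\Omega$ is an algebraically closed extension of $K$ of infinite transcendence degree. We use the basic structure and representation theory of $G$ as in \cite{Hu}, and Bass--Serre theory as in \cite{Se}.

In the setting of Theorem \ref{thm:lie} we choose $G$ as follows. Let $\fs$ be the Lie algebra of $S$. Put $k=\CC$ if $\fs$ has a complex structure, and $k=\R$ otherwise. Then $S$ is a $k$-analytic group and $\fs$ is absolutely simple over $k$. Let $G$ be the $k$-group $\Aut(\fs)^\circ$ and let $K=\CC$. The adjoint representation $\pi:S\to G(k)$ is a local isomorphism with kernel $Z(S)$.

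\begin{defi}
A subgroup $\Gamma<G(K)$ is \emph{admissible} if it is torsion-free, or if $K$ has characteristic zero, $G$ is simply laced and $\Gamma\cap Z(G)=1$. A subgroup $\Gamma<S$ is \emph{admissible} if $\pi$ maps it isomorphically onto an admissible subgroup of $G(K)$.
\end{defi}

Here is the group that is added in one step. Let $\Gamma$ be a group, and let $g,h\in\Gamma$ with $g\ne1$. Choose integers $m_1,m_2,m_3\ge3$ and signs $\epsilon_{ij}=\pm1$ for $1\le i\le3$ and $1\le j\le m_i$. Let $F$ be the free group on the $N=m_1+m_2+m_3$ letters $x_{ij}$. In $A=\Gamma*F$ put
\begin{equation}\label{eq:u}
u_i=\prod_{j=1}^{m_i}x_{ij}g^{\epsilon_{ij}}x_{ij}^{-1}\quad(i=1,2),\qquad
u_3=\Big(\prod_{j=1}^{m_3}x_{3j}g^{\epsilon_{3j}}x_{3j}^{-1}\Big)h^{-1}.
\end{equation}
Take two more letters $z_1,z_2$, set $z_3=1$ and $a_i=z_iu_iz_i^{-1}$, and define
\[
E=\langle A,z_1,z_2\mid a_1a_2a_3=1\rangle .
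\]
In $E$ the element $h$ is a product of $N$ conjugates of the elements $g^{\epsilon_{ij}}$. The next theorem is the technical core of the paper.

\begin{theorem}\label{thm:tec}
Let $\Gamma,g,h$ and $E$ be as above.
\begin{enumerate}
\item\label{t:tame} The group $E$ is a tame extension of $\Gamma$.
\item\label{t:alg} Suppose that $\Gamma<G(K)$ is admissible, that $m_1=m_2=m_3=\dim G$, and that all signs are $+1$. Then the inclusion of $\Gamma$ extends to an embedding $E\to G(\Omega)$.
\item\label{t:lie} Suppose that $\Gamma<S$ is countable and admissible, and let $O\subset S$ be a nonempty open set. Then, for a suitable choice of the $m_i$ and the signs, the inclusion of $\Gamma$ extends to an embedding $E\to S$ whose image meets $O$. This embedding remains injective after composition with $\pi$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:tec}
Every nontrivial admissible $L<G(K)$ has a tame extension $H<G(K')$, for some field $K'\supset K$, in which each element is a product of $3\dim G$ conjugates of any given nontrivial element. Every nontrivial countable admissible $L<S$ has a tame extension $H<S$ that is countable, dense and simple.
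\end{cor}

\begin{proof}
Consider a well-ordered increasing chain of groups $\Gamma_\iota$ that starts with $L$, takes unions at limit ordinals, and has $\Gamma_{\iota+1}$ a tame extension of $\Gamma_\iota$. We claim that its union is a tame extension of $L$. Malnormality is transitive and passes to unions, so each $\Gamma_\iota$ is malnormal in the union. Suppose that $w$ is not conjugate into $L$. The least $\iota$ for which $\Gamma_\iota$ contains a conjugate $w'$ of $w$ is a successor. Hence the centralizer of $w'$ in $\Gamma_\iota$ is infinite cyclic, and by malnormality it is the whole centralizer. This proves the claim.

Since $Z(G)$ is finite, a tame extension of an admissible group inside $G$ is admissible. So Theorem \ref{thm:tec} can be applied again at every stage of such a chain.

For the first assertion, well-order the pairs $(g,h)\in L^2$ with $g\ne1$. Apply Theorem \ref{thm:tec}(\ref{t:alg}) to them in turn, enlarging the group and the field each time and taking unions at limit ordinals. In the resulting group $L_1$, each such $h$ is a product of $3\dim G$ conjugates of $g$. Build $L_2$ from $L_1$ in the same way, and so on, and put $H=\bigcup_n L_n$.

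For the second assertion use Theorem \ref{thm:tec}(\ref{t:lie}) instead. In each round list in one sequence all triples $(g,h,O)$, where $O$ belongs to a countable base of nonempty open subsets of $S$. All the groups stay countable. Their union is dense, and it is normally generated by each of its nontrivial elements.
\end{proof}

\subsection{Generic constructions}
We use genericity in two senses. Let $X$ be an irreducible variety over $K$. A point $x\in X(\Omega)$ is \emph{generic} if it lies in no proper closed subvariety defined over $K$. Equivalently, $K(x)$ has transcendence degree $\dim X$ over $K$. A dominant morphism $X\to Y$ of irreducible $K$-varieties sends generic points to generic points. Conversely, every generic point $y\in Y(\Omega)$ lifts to a generic point of $X(\Omega)$, because the embedding $K(Y)\to\Omega$ defined by $y$ extends to $K(X)$.

Inside a Lie group we use Baire category instead.

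\begin{lemma}\label{lem:baire}
Let $X$ be an absolutely irreducible variety over a local field $k$ of characteristic zero. Let $M$ be a nonempty open subset, in the Hausdorff topology, of the manifold of smooth $k$-points of $X$. Then $M$ is not covered by countably many proper closed subvarieties of $X$.
\end{lemma}

\begin{proof}
Every nonempty open subset of $M$ is Zariski dense in $X$ \cite[Lemma 3.2]{PR}. So a proper closed subvariety meets $M$ in a closed nowhere dense set. Apply Baire's theorem to the locally compact space $M$.
\end{proof}

The next lemma supplies the dominant maps that we need. Let $\fg$ be the Lie algebra of $G$.

\begin{lemma}\label{lem:products}
\leavevmode
\begin{enumerate}
\item\label{p:diff} Let $g_1,\dots,g_m\in G(K)$. After right translation, the differential of $(y_j)\mapsto\prod_j y_jg_jy_j^{-1}$ at $(1,\dots,1)$ has image $\sum_j(1-\Ad g_j)\fg$. The same holds in $S$, with $\fs$ in place of $\fg$.
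\item\label{p:pair} If $G$ is simply connected or $K$ has characteristic zero, there are $b_1,b_2\in G(K)$ with $(1-\Ad b_1)\fg+(1-\Ad b_2)\fg=\fg$.
\item\label{p:dense} If $g\in G(K)$ is not central, the products of $\dim G$ conjugates of $g$ are Zariski dense in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{p:diff}) The image is $\sum_j\Ad(g_1\cdots g_{j-1})(1-\Ad g_j)\fg$. The claim follows by induction, since
\[
\Ad(g_1\cdots g_{j-1})-1=\sum_{i<j}(\Ad g_i-1)\Ad(g_{i+1}\cdots g_{j-1}).
\]

(\ref{p:pair}) Fix a maximal torus $T$ and a system of simple roots. For a root $\alpha$ let $c\mapsto e_\alpha(c)$ parametrize the root subgroup, and let $X_\alpha$ span the root space $\fg_\alpha$. Choose $b_1\in T$ with $\alpha(b_1)\neq1$ for all $\alpha$, so that $(1-\Ad b_1)\fg=\bigoplus_\alpha\fg_\alpha$. Let $d$ be the product of the $e_{-\alpha}(1)$ over the simple roots, in any order, and put $b_2=db_1d^{-1}$.

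If $\alpha\ne\beta$ are simple, then $e_{-\beta}(1)$ fixes $X_\alpha$. Hence, for simple $\alpha$, the component of $\Ad(d)X_\alpha$ in $\operatorname{Lie}T$ is a nonzero multiple of the coroot vector $H_\alpha$. Under either hypothesis these vectors span $\operatorname{Lie}T$. Since $\Ad(d)X_\alpha\in(1-\Ad b_2)\fg$, we are done.

(\ref{p:dense}) Let $D_j$ be the closure of the set of products of $j$ conjugates of $g$. It is irreducible and invariant under conjugation, and $\dim D_1\ge1$. Suppose that $\dim D_{j+1}=\dim D_j$. Then $D_jc=D_{j+1}$ for every conjugate $c$ of $g$. So the stabilizer of $D_j$ under right translation is an infinite closed normal subgroup of $G$, and $D_j=G$. Thus $\dim D_j\ge\min(j,\dim G)$.
\end{proof}

\subsection{Projective dynamics}
Fix a maximal torus and a Borel subgroup $T<B<G$. Let $\theta$ be the highest root, and let $V$ be the irreducible $G$-module of highest weight $\theta$. All traces and eigenvalues below refer to $V$.

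The root $-\theta$ is conjugate to $\theta$ under the Weyl group. So $V$ is self-dual and carries a nondegenerate invariant bilinear form $(\cdot,\cdot)$, which pairs the weight space $V_\mu$ with $V_{-\mu}$. Every weight of $V$ has length at most that of $\theta$. The extremal weights are the long roots, and they have multiplicity one. In the simply laced case all roots count as long.

Let $v^\pm$ span $V_{\pm\theta}$ and put $\cC=Gv^+$. This is an irreducible variety that spans $V$ and is stable under nonzero scalars. It contains every nonzero vector whose weight is a long root. The set $\cC\cup\{0\}$ is Zariski closed, being the cone over the closed orbit in the projective space of $V$.

For a weight $\mu$ of $V$ we have $|\langle\mu,\theta^\vee\rangle|\le2$, with equality only when $\mu=\pm\theta$. Therefore the operator $s^2\theta^\vee(s^{\mp1})$ is a polynomial in $s$, and its value at $s=0$ is the projection
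\begin{equation}\label{eq:limit}
\eta\longmapsto\frac{(v^\mp,\eta)}{(v^\mp,v^\pm)}\,v^\pm .
\end{equation}

\begin{lemma}\label{lem:visible}
Let $\Gamma<G(K)$ be admissible and let $1\ne\gamma\in\Gamma$. Then $(\xi,\gamma\xi)\ne0$ for some $\xi\in\cC$.
\end{lemma}

\begin{proof}
Let $\cN$ be the set of all $\gamma\in G(K)$ such that $(\xi,\gamma\xi)=0$ for every $\xi\in\cC$. It is closed and invariant under conjugation. We first show that
\begin{equation}\label{eq:notN}
e_\alpha(c)\,t\notin\cN\qquad\text{for every long root $\alpha$, every $c\ne0$ and every $t\in T$.}
\end{equation}
Let $\xi\in\cC$ have weight $-\alpha$. The root subgroup $U_{-\alpha}$ fixes $\xi$. Also $e_\alpha(c)\in U_{-\alpha}nU_{-\alpha}$ for some $n$ representing the reflection in $\alpha$. So $(\xi,e_\alpha(c)t\xi)=\alpha(t)^{-1}(\xi,n\xi)$, which is nonzero because $n\xi$ has weight $\alpha$.

Now let $\gamma\in\cN$, with Jordan decomposition $\gamma=\gamma_s\gamma_u$. After conjugation $\gamma_s\in T$ and $\gamma_u\in B$. Contracting $\gamma_u$ by a cocharacter of $T$ shows that $\gamma_s\in\cN$. We have
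\[
e_\alpha(1)\gamma_se_\alpha(1)^{-1}=e_\alpha(1-\alpha(\gamma_s))\gamma_s,
\]
so \eqref{eq:notN} gives $\alpha(\gamma_s)=1$ for every long root $\alpha$. The long roots generate a subgroup of finite index in the character group of $T$. Hence $\gamma_s$ has finite order, and it is central if $G$ is simply laced. In positive characteristic it follows that $\gamma$ has finite order, as required.

In characteristic zero it remains to show that $\gamma_u=1$. The group $J=Z_G(\gamma_s)^\circ$ is reductive and contains $T$ and $\gamma_u$. Its roots include all the long roots of $G$. These have full rank, so $J$ is semisimple and each of its simple factors has a root that is long in $G$. The highest root of each factor is then long in $G$.

In a simple Lie algebra, the closure of every nonzero nilpotent orbit contains the highest root vectors \cite[Theorem 4.3.3]{CM}. So if $\gamma_u\ne1$, the closure of its $J$-conjugacy class contains $e_\alpha(1)$ for some long root $\alpha$. Then $e_\alpha(1)\gamma_s\in\cN$, contrary to \eqref{eq:notN}.
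\end{proof}

Suppose that $\Omega$ is given a non-archimedean absolute value. We measure operators on $V\otimes\Omega$ by the largest absolute value of an entry, in a fixed $K$-basis of $V$. An element $u\in G(\Omega)$ is \emph{proximal} if it has an eigenvalue $\lambda$ of algebraic multiplicity one whose absolute value exceeds that of all the others. We call $\lambda$ the \emph{top eigenvalue}.

\begin{lemma}\label{lem:prox}
Let $u$ be proximal with top eigenvalue $\lambda$. Then the limits $\Pi^\pm=\lim_{n\to\infty}\lambda^{-n}u^{\pm n}$ exist. There are eigenvectors $\xi^\pm\in\cC(\Omega)$ of $u$ and scalars $c^\pm\ne0$ such that
\[
\Pi^\pm\eta=c^\pm(\xi^\mp,\eta)\,\xi^\pm\qquad\text{for all }\eta.
\]
\end{lemma}

\begin{proof}
By the Jordan normal form, $\Pi^+$ exists and has rank one. The operators $u$ and $u^{-1}$ are adjoint to each other, so $\Pi^-$ exists as well, and $\Pi^+$ and $\Pi^-$ are adjoint to each other. If $\xi^\pm$ spans the image of $\Pi^\pm$, then $\ker\Pi^\pm=\{\eta:(\xi^\mp,\eta)=0\}$, which gives the formula. Since $\cC$ spans $V$, some $\eta\in\cC$ has $\Pi^\pm\eta\ne0$. This vector is a limit of points of the closed cone $\cC(\Omega)\cup\{0\}$, so $\xi^\pm\in\cC(\Omega)$.
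\end{proof}

\subsection{Linearity of free products}
In this subsection $\Gamma$ is any group, $F$ is free on finitely many generators $x_1,\dots,x_N$, and $A=\Gamma*F$. A \emph{letter} is a generator of $F$ or its inverse. Every $w\in A$ has a reduced expression
\begin{equation}\label{eq:reduced}
w=\gamma_0y_1\gamma_1\cdots y_\ell\gamma_\ell ,
\end{equation}
where the $y_r$ are letters, $\gamma_r\in\Gamma$, and $\gamma_r\ne1$ whenever $y_{r+1}=y_r^{-1}$. Write $\ell(w)=\ell$.

The group $A$ acts on a tree with vertex set $A/\Gamma$. For each $w\in A$ and each letter $y$ there is an oriented edge from $w\Gamma$ to $wy\Gamma$ labelled $y$, whose reverse is labelled $y^{-1}$. The action preserves labels and is free on oriented edges. If $o$ is the vertex $\Gamma$, then $\ell(w)=d(o,wo)$.

We call $u$ \emph{cyclically reduced} if $\ell(u^2)=2\ell(u)>0$. Such an element translates by $\ell(u)$ along an axis $\Ax(u)$ through $o$. Every element that is not conjugate into $\Gamma$ is conjugate to a cyclically reduced one.

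\begin{defi}
Let $u_1,u_2,u_3\in A$ be cyclically reduced. A triple $(i,w,j)$ with $w\in A$ is \emph{pinched} if $i=j$ and $w\in\langle u_i\rangle$. The elements $u_1,u_2,u_3$ are \emph{independent} if $\Ax(u_i)\cap w\Ax(u_j)$ is bounded whenever $(i,w,j)$ is not pinched.
\end{defi}

\begin{lemma}\label{lem:indep}
The elements $u_1,u_2,u_3$ of \eqref{eq:u} are independent in $\Gamma*F$. The elements $a_1$, $a_2$ and $a_3=(a_1a_2)^{-1}$ are independent in the free group $P$ on $a_1,a_2$.
\end{lemma}

\begin{proof}
The $u_i$ are cyclically reduced. The labels along $\Ax(u_i)$ repeat the period
\[
x_{i1},\,x_{i1}^{-1},\,x_{i2},\,x_{i2}^{-1},\,\dots,\,x_{im_i},\,x_{im_i}^{-1}.
\]
Suppose that $w$ maps a ray of $\Ax(u_j)$ into $\Ax(u_i)$. Comparing labels gives $i=j$. Reading the axis backwards reverses the cyclic order of $x_{i1},\dots,x_{im_i}$. Since $m_i\ge3$, the element $w$ must preserve the direction. Each label occurs once in a period, so $we=u_i^ne$ for some edge $e$ and some $n$. Hence $w=u_i^n$. The same argument applies in $P$, where the three periods are $(a_1)$, $(a_2)$ and $(a_2^{-1},a_1^{-1})$.
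\end{proof}

The next proposition refines \cite{GG} and \cite{Sh} in the direction we need. Besides embedding the free product, it puts the attracting vectors of independent elements in general position.

\begin{prop}\label{prop:free}
Let $\Gamma<G(K)$ be admissible. Let $\phi:A\to G(\Omega)$ be a homomorphism that is the identity on $\Gamma$ and sends $(x_1,\dots,x_N)$ to a generic point of $G^N$. Then $\Omega$ has a non-archimedean absolute value, trivial on $K$, with the following properties.
\begin{enumerate}
\item\label{f:prox} If $u$ is cyclically reduced, then $\phi(u)$ is proximal and its top eigenvalue has absolute value greater than $1$. In particular $\phi$ is injective.
\item\label{f:pos} Let $u_1,u_2,u_3$ be independent, and let $\xi_i^\pm$ be the vectors attached to $\phi(u_i)$ by Lemma \ref{lem:prox}. If $(i,w,j)$ is not pinched, then
\[
(\xi_i^+,\phi(w)\xi_j^+)\ne0\qquad\text{and}\qquad(\xi_i^-,\phi(w)\xi_j^-)\ne0 .
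\]
\end{enumerate}
\end{prop}

\begin{proof}
The morphism
\[
(G\times G)^N\times\mathbf{G}_m\to G^N,\qquad ((c_r,d_r)_r,s)\mapsto\big(c_r\theta^\vee(s^{-1})d_r^{-1}\big)_r
\]
is surjective. So we can write $\phi(x_r)=c_r\theta^\vee(s^{-1})d_r^{-1}$ with $((c_r,d_r)_r,s)$ generic. Let $K_1$ be the field generated over $K$ by the coordinates of all the $c_r$ and $d_r$. Then $s$ is transcendental over $K_1$. Take an $s$-adic absolute value on $K_1(s)$, trivial on $K_1$, and extend it to $\Omega$. Put $q=|s|^{-2}>1$.

Set $\zeta(x_r)=c_rv^+$ and $\zeta(x_r^{-1})=d_rv^-$. By \eqref{eq:limit}, for every letter $y$ the operator $s^2\phi(y)$ has entries in $K_1[s]$. Modulo $s$ it is a nonzero multiple of
\[
\eta\mapsto(\zeta(y^{-1}),\eta)\,\zeta(y).
\]
The vectors $\zeta(y)$ form a generic point of $\cC^{2N}$. Hence, for letters $y,y'$ and $\gamma\in\Gamma$,
\begin{equation}\label{eq:general}
(\zeta(y),\gamma\zeta(y'))\ne0\qquad\text{unless $y=y'$ and $\gamma=1$.}
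\end{equation}
For $y\ne y'$ this holds because $\cC$ spans $V$. For $y=y'$ it follows from Lemma \ref{lem:visible}.

Let $w$ be as in \eqref{eq:reduced}, with $\ell\ge1$. Modulo $s$, the operator $s^{2\ell}\phi(w)$ is a nonzero multiple of
\[
\eta\longmapsto\prod_{r=1}^{\ell-1}\big(\zeta(y_r^{-1}),\gamma_r\zeta(y_{r+1})\big)\cdot\big(\zeta(y_\ell^{-1}),\gamma_\ell\eta\big)\,\gamma_0\zeta(y_1).
\]
By \eqref{eq:general} this operator has rank one. Elements of $\Gamma$ have norm $1$, so
\begin{equation}\label{eq:norm}
\|\phi(w)\|=q^{\ell(w)}\qquad\text{for all }w\in A.
\end{equation}
If $w$ is cyclically reduced, then $(\zeta(y_\ell^{-1}),\gamma_\ell\gamma_0\zeta(y_1))\ne0$ as well, so the rank one operator has nonzero trace. The characteristic polynomial of $s^{2\ell}\phi(w)$ then has one root of absolute value $1$, and all its other roots are smaller. Thus $\phi(w)$ is proximal, with top eigenvalue of absolute value $q^{\ell(w)}$. This proves (\ref{f:prox}).

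For (\ref{f:pos}), let $\lambda_i$ and $\Pi_i^\pm$ be the top eigenvalue and the limits attached to $\phi(u_i)$. The lines $\Ax(u_i)$ and $w\Ax(u_j)$ have bounded intersection. So there is a constant $C$ such that, for all $n\in\Z$,
\[
\ell(u_i^{-n}wu_j^n)=d(u_i^no,wu_j^no)\ge|n|\big(\ell(u_i)+\ell(u_j)\big)-C.
\]
By \eqref{eq:norm}, the operator
\[
\Pi_i^\mp\phi(w)\Pi_j^\pm=\lim_{n\to\infty}(\lambda_i\lambda_j)^{-n}\phi(u_i^{\mp n}wu_j^{\pm n})
\]
has norm at least $q^{-C}$. By Lemma \ref{lem:prox} it has $(\xi_i^\pm,\phi(w)\xi_j^\pm)$ as a scalar factor, so this scalar is nonzero.
\end{proof}

On the pair of pants we shall not be free to choose the eigenvectors, since they will be dictated by the other side of the gluing. So we need general position for all choices.

\begin{prop}\label{prop:pants}
Let $P,a_1,a_2,a_3$ be as in Lemma \ref{lem:indep}, and let $\psi:P\to G(\Omega)$ send $(a_1,a_2)$ to a generic point of $G^2$. Let $\eta_i\in\cC(\Omega)$ be any eigenvector of $\psi(a_i)$, for $i=1,2,3$. If $(i,p,j)$ is not pinched with respect to $a_1,a_2,a_3$, then $(\eta_i,\psi(p)\eta_j)\ne0$.
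\end{prop}

\begin{proof}
Let $Y$ be the variety of tuples $(b_1,b_2,B_1,B_2,B_3)$, where the $B_i$ are Borel subgroups, $B_1$ is opposite to $B_2$, and $b_i\in B_i$ for $i=1,2,3$, with $b_3=(b_1b_2)^{-1}$.

We claim that $Y$ is irreducible. Let $B^-=U^-T$ be the Borel subgroup opposite to $B$ that contains $T$, with unipotent radical $U^-$. The pairs $(d,b)\in G\times B$ with $dbd^{-1}\in U^-B$ form a nonempty open set $D$. For such a pair write $dbd^{-1}=nb'$, where $n\in U^-$ and $b'\in B$ depend regularly on $(d,b)$. Send $(c,t,(d,b))\in G\times T\times D$ to the conjugate by $c$ of
\[
(nt,\ t^{-1}b',\ B^-,\ B,\ dBd^{-1}).
\]
Since $G$ is transitive on pairs of opposite Borel subgroups, this morphism maps an irreducible variety onto $Y$. The claim follows.

Now put $b_i=\psi(a_i)$ and let $B_i$ be any Borel subgroup over $\Omega$ containing $b_i$. We claim that $(b_1,b_2,B_1,B_2,B_3)$ is a generic point of $Y$. The variety $\widetilde G$ of pairs $(b,B')$, with $B'$ a Borel subgroup containing $b$, is irreducible of dimension $\dim G$. By transcendence degree, $((b_1,B_1),(b_2,B_2))$ is generic in $\widetilde G^2$. So $B_1$ and $B_2$ are opposite, our tuple lies in $Y(\Omega)$, and the projection $Y\to G^2$ is dominant. Each $b_i$ is generic in $G$, hence regular semisimple, and so lies in only finitely many Borel subgroups. Thus $\dim Y=2\dim G$, and the tuple is generic by transcendence degree.

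Every Borel subgroup $B'$ stabilizes a unique line $\Lambda(B')$ in $V$, and $\Lambda$ is a morphism. If $\eta\in\cC(\Omega)$ is an eigenvector of $b\in G(\Omega)$, then the stabilizer of the line $\Omega\eta$ is a parabolic subgroup containing $b$. Some Borel subgroup $B'$ of this parabolic contains $b$, and $\Lambda(B')=\Omega\eta$. So every choice of $\eta_1,\eta_2,\eta_3$ comes from a generic point of $Y$.

The condition
\[
\big(\Lambda(B_i),\,p(b_1,b_2)\Lambda(B_j)\big)\ne0
\]
defines an open subset of $Y$ over $K$. By Lemma \ref{lem:indep} and Proposition \ref{prop:free}(\ref{f:pos}), applied with $\Gamma=1$, it holds for one choice of eigenvectors. So this open set is nonempty, and it contains every generic point of $Y$.
\end{proof}

\subsection{Proof of the main theorems}
We return to the notation of Section \ref{sec:ind}. The group $E$ is the fundamental group of a graph of groups with two vertices and three edges. The vertex groups are $A$ and the free group $P=\langle a_1,a_2\rangle$. The $i$-th edge identifies $\langle u_i\rangle$ with $\langle a_i\rangle$. The third edge is a maximal tree, and $z_1,z_2$ are the stable letters. In particular $A$ and $P$ embed in $E$.

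\begin{proof}[Proof of Theorem \ref{thm:tec}(\ref{t:tame})]
By Lemma \ref{lem:indep}, we have $\langle u_i\rangle\cap w\langle u_j\rangle w^{-1}=1$ for $w\in A$ unless $(i,w,j)$ is pinched. The same holds for the $a_i$ in $P$. So in the Bass--Serre tree of $E$ no nontrivial element fixes two distinct adjacent edges. Distinct vertices of the same type are at distance at least two, so $A$ and $P$ are malnormal in $E$. The free factor $\Gamma$ is malnormal in $A$, and hence in $E$.

Suppose that $w$ is not conjugate into $\Gamma$. If $w$ is hyperbolic in this tree, its centralizer acts faithfully by translations on its axis, and so is infinite cyclic. Otherwise we may assume that $w$ lies in $A$ or in $P$. By malnormality its centralizer lies in the same vertex group. We then apply the same argument to the tree of the free product $A$ or of the free group $P$.
\end{proof}

From now on $\Gamma<G(K)$ is admissible. The homomorphisms $\rho:E\to G$ that extend the inclusion of $\Gamma$ are the points of the $K$-variety
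\[
R=\{(x,z_1,z_2)\in G^N\times G^2:\ a_1a_2a_3=1\}.
\]
Restriction to the two vertex groups gives morphisms
\[
\pr_A:R\to G^N,\quad\rho\mapsto(\rho(x_{ij})),\qquad
\pr_P:R\to G^2,\quad\rho\mapsto(\rho(a_1),\rho(a_2)).
\]
Call an irreducible component of $R$ \emph{dominant} if both morphisms are dominant on it.

\begin{theorem}[Gluing a pair of pants]\label{thm:glue}
Let $X$ be a dominant component of $R$. For every $1\ne w\in E$, the equation $\rho(w)=1$ defines a proper closed subvariety of $X$.
\end{theorem}

\begin{proof}
It suffices to find one point of $X(\Omega)$ that does not kill $w$. Let $\rho\in X(\Omega)$ be generic. Then $\pr_A(\rho)$ and $\pr_P(\rho)$ are generic, so $\rho$ is injective on $A$ and on $P$ by Proposition \ref{prop:free}. We may therefore assume that $w$ is conjugate into neither of these groups.

Since $z_3=1$, every element of $E$ is a product of blocks $fz_i^{-1}pz_j$ with $f\in A$ and $p\in P$. Replace $w$ by a conjugate that needs the fewest blocks, and write
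\[
w=\prod_{l=1}^rf_l\,z_{i_l}^{-1}\,p_l\,z_{j_l},\qquad r\ge1,
\]
with indices $l$ read modulo $r$. Then no triple $(i_l,p_l,j_l)$ is pinched in $P$, and no triple $(j_{l-1},f_l,i_l)$ is pinched in $A$. Otherwise we could apply one of the relations $z_i^{-1}a_i^nz_i=u_i^n$ and $z_iu_i^nz_i^{-1}=a_i^n$. For $r\ge2$ this would lower the number of blocks. For $r=1$ it would conjugate $w$ into $A$ or $P$.

Consider the twist along the three boundary curves,
\[
\tau:R\to R,\qquad(x,z_1,z_2)\mapsto(x,\ u_3^{-1}z_1u_1,\ u_3^{-1}z_2u_2),
\]
where $u_i=u_i(x)$. It replaces every $a_i$ by $u_3^{-1}a_iu_3$, so it is an automorphism of $R$ defined over $K$. It permutes the finitely many components of $R$. Hence $\rho_n=\tau^n(\rho)$ lies in $X(\Omega)$ for all multiples $n$ of some positive integer. Direct substitution gives
\begin{equation}\label{eq:twist}
\rho_n(w)=\prod_{l=1}^r\rho(f_l)\,\rho(u_{i_l})^{-n}\,\rho(z_{i_l}^{-1}p_lz_{j_l})\,\rho(u_{j_l})^{n}.
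\end{equation}

Give $\Omega$ the absolute value that Proposition \ref{prop:free} provides for $\rho|_A$. Let $\lambda_i$, $\Pi_i^\pm$ and $\xi_i^\pm$ be the data of the proximal element $\rho(u_i)$. Put $\lambda=\prod_l\lambda_{i_l}\lambda_{j_l}$, so that $|\lambda|>1$. By \eqref{eq:twist},
\[
\lim_{n\to\infty}\lambda^{-n}\tr\rho_n(w)=\tr\prod_{l=1}^r\rho(f_l)\,\Pi_{i_l}^-\,\rho(z_{i_l}^{-1}p_lz_{j_l})\,\Pi_{j_l}^+ .
\]
The vector $\eta_i=\rho(z_i)\xi_i^+$ lies in $\cC(\Omega)$ and is an eigenvector of $\rho(a_i)$. By Lemma \ref{lem:prox} and the invariance of the form, the right hand side is a nonzero multiple of
\[
\prod_{l=1}^r\big(\xi_{j_{l-1}}^-,\rho(f_l)\xi_{i_l}^-\big)\cdot\prod_{l=1}^r\big(\eta_{i_l},\rho(p_l)\eta_{j_l}\big).
\]
The first product is nonzero by Lemma \ref{lem:indep} and Proposition \ref{prop:free}(\ref{f:pos}). The second is nonzero by Proposition \ref{prop:pants}. Hence $|\tr\rho_n(w)|\to\infty$, and $\rho_n(w)\ne1$ for all large $n$.
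\end{proof}

It remains to find a dominant component. In the Lie case it must also have enough points that come from $S$.

\begin{proof}[Proof of Theorem \ref{thm:tec}(\ref{t:alg})]
Since $\Gamma$ is admissible, $g$ is not central. The words $u_1,u_2,u_3$ involve disjoint sets of letters, so by Lemma \ref{lem:products}(\ref{p:dense}) the morphism $u=(u_1,u_2,u_3):G^N\to G^3$ is dominant. Consider the variety
\[
Q=\{(b_1,b_2,b_3,z_1,z_2)\in G^5:\ z_1b_1z_1^{-1}\,z_2b_2z_2^{-1}\,b_3=1\}\cong G^4 .
\]
It maps onto $G^2$ by $(z_1b_1z_1^{-1},z_2b_2z_2^{-1})$. Its projection to $G^3$ by $(b_1,b_2,b_3)$ is dominant. Indeed, if $G$ is simply connected, this projection has surjective differential at some point with $z_1=z_2=1$, by Lemma \ref{lem:products}(\ref{p:diff}) and (\ref{p:pair}). The general case follows by passing to the simply connected cover.

Let $x\in G^N(\Omega)$ be generic. Then $u(x)$ is generic in $G^3$, so it lifts to a generic point $(u(x),z_1,z_2)$ of $Q$. The point $(x,z_1,z_2)\in R(\Omega)$ has generic images under both $\pr_A$ and $\pr_P$. So any component $X$ containing it is dominant. By Theorem \ref{thm:glue}, a generic point of $X(\Omega)$ is an injective homomorphism.
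\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tec}(\ref{t:lie})]
The sum of the subspaces $(1-\Ad g')\fs$, over all conjugates $g'$ of $g$ in $S$, is a nonzero ideal of $\fs$. So finitely many of them already add up to $\fs$. By Lemma \ref{lem:products}(\ref{p:diff}) the normal closure of $g$ has nonempty interior. Since $S$ is connected, this normal closure is $S$.

Consequently, for every $b\in S$ there are $m\ge3$, signs $\epsilon_j$, and a point of $O\times S^{m-1}$ at which the map $(x_j)\mapsto\prod_jx_jg^{\epsilon_j}x_j^{-1}$ is a submersion with value $b$. To see this, start with any $x_1\in O$. Append at least two conjugates of $g$, enough to make the differential surjective. Then append conjugates of $g^{\pm1}$ until the product is $b$.

The condition in Lemma \ref{lem:products}(\ref{p:pair}) is Zariski open, and $\pi(S)$ is open in $G(k)$. So by Lemma \ref{lem:baire} we can choose $b_1,b_2\in S$ with
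\[
(1-\Ad b_1)\fs+(1-\Ad b_2)\fs=\fs .
\]
Put $b_3=(b_1b_2)^{-1}$, and apply the previous paragraph to $b_1$, $b_2$ and $b_3h$. This determines the $m_i$ and the signs. It also gives a point $x^0\in S^N$, with $x^0_{11}\in O$, at which $u=(u_1,u_2,u_3):S^N\to S^3$ is a submersion with value $(b_1,b_2,b_3)$.

Let $\Psi:S^N\times S^2\to S$ be the map $(x,z_1,z_2)\mapsto a_1a_2a_3$. The points of $\Psi^{-1}(1)$ are the homomorphisms $E\to S$ that extend the inclusion of $\Gamma$. One of them is $\sigma_0=(x^0,1,1)$. By Lemma \ref{lem:products}(\ref{p:diff}), the partial differential of $\Psi$ with respect to $(z_1,z_2)$ is surjective at $\sigma_0$. So $\Psi^{-1}(1)$ is a manifold near $\sigma_0$, and its projection to $S^N$ is a submersion at $\sigma_0$.

The map $(a_1,a_2):\Psi^{-1}(1)\to S^2$ is a submersion at $\sigma_0$ too. This holds already on the slice $z_1=z_2=1$. Indeed the slice is the preimage under $u$ of the submanifold $\{(c_1,c_2,c_3):c_1c_2c_3=1\}\cong S^2$, and $u$ is a submersion at $x^0$.

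Now form the variety $R$ for the admissible group $\pi(\Gamma)\cong\Gamma$. It is defined over $k$. Since $\pi$ is a local isomorphism, the defining map $G^{N+2}\to G$ has surjective differential at $\pi(\sigma_0)$. Thus $\pi(\sigma_0)$ is a smooth $k$-point of $R$. It lies on a unique component $X$, which is therefore defined over $k$.

The map $\pi$ sends a small open neighbourhood $M$ of $\sigma_0$ in $\Psi^{-1}(1)$ homeomorphically onto an open set of smooth $k$-points of $X$. We may assume that $x_{11}\in O$ throughout $M$. By the two submersion statements, $\pr_A(\pi(M))$ and $\pr_P(\pi(M))$ contain nonempty open subsets of $G(k)^N$ and $G(k)^2$. These are Zariski dense, so $X$ is dominant.

The group $E$ is countable. By Theorem \ref{thm:glue} and Lemma \ref{lem:baire}, there is $\sigma\in M$ such that $\pi(\sigma(w))\ne1$ for all $1\ne w\in E$. This is the required embedding.
\end{proof}

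\begin{proof}[Proof of Theorems \ref{thm:lie} and \ref{thm:alg}]
In both theorems the hypotheses say that $L$ is admissible. If $L$ is trivial, replace it by an admissible infinite cyclic group. Such a group exists in $S$ by Lemma \ref{lem:baire}, and it exists in $G(\Omega)$ because a generic element has infinite order. A tame extension of an infinite cyclic group is also a tame extension of the trivial group. So we may assume that $L\ne1$.

Corollary \ref{cor:tec} now gives a simple tame extension $H$ of $L$ with the additional properties stated in the respective theorem. Every element of finite order in $H$ is conjugate into $L$, so $H$ is torsion-free whenever $L$ is.
\end{proof}

\begin{remark}
Once $\pi$ was fixed, the connectedness of $S$ served only to show that every noncentral element normally generates $S$. This is also true for $S=G(k)$, where $k$ is a finite extension of $\Q_p$ and $G$ is a simply connected, absolutely almost simple, isotropic $k$-group \cite[Section 7.2]{PR}. Taking $K=\overline{k}$ and $\pi$ the identity, the same proof gives Theorem \ref{thm:lie} for these groups. For example, $\SL_n(\Q_p)$ has dense torsion-free simple subgroups for all $n\ge2$.
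\end{remark}

\end{document}
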